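\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\eg}{\widetilde{g}_4}
\newcommand{\ieg}{\widetilde{ig}_4}
\newcommand{\cg}[1]{g_4^{(#1)}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Diff}{Diff}

\title{Homotopy coherence and equivariant surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The slice genus and the isotopy-equivariant slice genus of a strongly invertible knot are the first two terms of a nondecreasing sequence of coherent genera, which is bounded by the equivariant slice genus. We prove that every bounded nondecreasing sequence of nonnegative integers occurs, and that it occurs for a knot which is topologically equivariantly slice. We deduce that there are strong corks of every order of coherence. We also show that the homotopy coherent Nielsen realization problem for closed simply connected $4$-manifolds has obstructions in arbitrarily high degree.
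\end{abstract}

\maketitle

\section{Introduction}

A symmetry of a knot can extend over a slice surface in more than one sense. It may preserve the surface, or it may only preserve its isotopy class. For a strongly invertible knot $(K,\tau)$, these conditions define the equivariant slice genus $\eg(K)$ \cite{Sakuma, BI} and the isotopy-equivariant slice genus $\ieg(K)$ \cite{DMS}. Lower bounds for $\ieg$ are closely tied to exotic disks and corks \cite{DHM, DMS, Sano, Sano2, DMT}. Dai-Mallick-Stoffregen \cite{DMS} showed that $\ieg - g_4$ is unbounded. Borodzik-Dai-Mallick-Stoffregen \cite{BDMS} then showed that $\eg - \ieg$ is unbounded, using a Borel construction on Bar-Natan homology.

An isotopy from $\Sigma$ to $\tau\Sigma$ is only the first piece of data that an invariant surface provides. Together with its image under $\tau$, it forms a loop of surfaces, and one can ask for this loop to be null-homotopic. A null-homotopy and its image form a $2$-sphere of surfaces, and so on. In this paper we show that each of these infinitely many conditions is new, and we determine all of the relations among the resulting genera. We then obtain related results for corks and for closed $4$-manifolds.

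\subsection{Coherent slice genera}
We write $\tau$ both for the standard involution of $S^3$ and for its linear extension over $B^4$.

\begin{defn}
An \emph{$n$-coherent family} for $K$ is a continuous family of smooth, connected, oriented surfaces $\Sigma_x \subset B^4$ with boundary $K$, indexed by $x \in S^n$, such that $\Sigma_{-x} = \tau(\Sigma_x)$ setwise. The \emph{$n$-coherent slice genus} $\cg{n}(K)$ is the least genus of such a family.
\end{defn}

A $0$-coherent family is determined by one surface, and a $1$-coherent family by an isotopy from a surface to its image. Families restrict to equators, and an invariant surface is a constant family. Hence
\[
g_4(K) = \cg{0}(K) \;\le\; \ieg(K) = \cg{1}(K) \;\le\; \cg{2}(K) \;\le\; \cdots \;\le\; \eg(K).
\]
Our main result says that the sequence $\cg{n}(K)$ is subject to no other constraint.

\begin{thm}\label{thm:main}
Let $a_0 \le a_1 \le a_2 \le \cdots$ be a bounded sequence of nonnegative integers. There is a strongly invertible knot $K$ such that
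\[
\cg{n}(K) = a_n \text{ for all } n \ge 0 \qquad \text{and} \qquad \eg(K) = \max_n a_n.
\]
Moreover, $K$ bounds a locally flat disk in $B^4$ which is invariant under $\tau$.
\end{thm}

The sequences $(0,m,m,\ldots)$ and $(0,0,m,m,\ldots)$ already contain the two unboundedness results above. More generally, for any $n$ and $m$ there is a knot with an $n$-coherent family of slice disks, for which every $(n+1)$-coherent family has genus at least $m$. This is an exotic phenomenon, since the topological analogues of all of the genera vanish. Our lower bounds also hold for bundles of homology balls. In particular, the value of $\eg(K)$ does not change if we allow arbitrary smooth extensions of $\tau$.

\subsection{Strong corks}
Let $\tau$ be an involution of a closed $3$-manifold $Y = \partial W$. We say that $\tau$ \emph{extends $n$-coherently} over $W$ if there is a smooth $W$-bundle over $\RP^n$ whose fiberwise boundary is $(S^n \times Y)/(-1,\tau)$. For $n = 0$ this is no condition, and for $n=1$ it says that $\tau$ extends to a diffeomorphism. An extension as a smooth involution gives such a bundle for all $n$. Strong corks, first found by Lin-Ruberman-Saveliev \cite{LRS} and studied further in \cite{DHM}, are the case $n=0$ of the following.

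\begin{thm}\label{thm:cork}
For every $n \ge 0$ there is a compact contractible smooth $4$-manifold $W$ and an involution $\tau$ of $Y = \partial W$ such that:
\begin{enumerate}
\item $\tau$ extends $n$-coherently over $W$;
\item $\tau$ does not extend $(n+1)$-coherently over any integer homology ball; and,
\item $\tau$ extends to a locally linear topological involution of $W$.
\end{enumerate}
\end{thm}

\subsection{Closed $4$-manifolds}
Following Lin-Sha \cite{LS}, an order two element $f \in \pi_0 \Diff(X)$ is \emph{$n$-realizable} if it is the monodromy of a smooth $X$-bundle over $\RP^n$. It is \emph{homotopy coherently realizable} if it is the monodromy of a bundle over $\RP^\infty$. Every such $f$ is $2$-realizable. Lin-Sha give examples on $K3$ which are not $3$-realizable, and so recover the failure of Nielsen realization \cite{BK, FL}. We show that no finite stage decides the problem.

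\begin{thm}\label{thm:closed}
For every $n$ there is a closed, simply connected, smooth $4$-manifold $X$ and an order two element of $\pi_0\Diff(X)$ which is $n$-realizable but is not homotopy coherently realizable.
\end{thm}

In contrast with Theorems~\ref{thm:main} and \ref{thm:cork}, we do not determine the exact degree of the first obstruction here.

\subsection{Outline of the proofs}
Our knots bound invariant Seifert surfaces whose bands come in pairs exchanged by $\tau$. The bands are tied into iterated Whitehead doubles with modified clasps. The core of a band bounds a disk as soon as any one of its modified clasps is capped off, and a clasp and its image under $\tau$ can be capped off separately but not simultaneously. With $n+1$ clasps, the possible choices form the boundary of a cross-polytope, which is $S^n$ with the antipodal action. This gives the upper bounds.

On the other hand, each pair of modified clasps can be returned to its usual form in one copy of $S^2 \times S^2$, together with some blow-ups. Doing this to $n$ of them leads to a strongly quasipositive knot. A family over $\RP^n$ compensates for exactly $n$ such summands in Seiberg-Witten theory. This gives the matching lower bounds.

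\subsection{Comparison with other works}
We do not use Khovanov homology, although the definition of $\cg{n}$ is suggested by the truncated Borel complexes of \cite{BDMS}. We do not claim that the invariants of \cite{BDMS} bound $\cg{n}$, and we do not address whether $\eg = \max_n \cg{n}$ for all knots. Homotopy coherent actions on $4$-manifolds have been studied by Kang-Park-Taniguchi \cite{KPT1, KPT2} and Lin-Sha \cite{LS}, who in particular find coherent actions which do not come from genuine ones.

Section~\ref{sec:bennequin} adapts the proof of the Thom conjecture by Kronheimer-Mrowka \cite{KM} and its local form due to Rudolph \cite{Rud93}. Trading copies of $S^2 \times S^2$ for parameters by wall crossing goes back to Ruberman \cite{Rub}; see \cite{LL, AR} for higher-dimensional families. Adjunction inequalities in families appear in work of Konno \cite{Konno} and Baraglia \cite{Bar24}, and families twisted by charge conjugation are used by Konno-Lin \cite{KL}. For a single invariant surface, the corresponding tool is the Real adjunction inequality \cite{TW, Bar25}. The disks of Section~\ref{sec:disks} are built from the contraction of capped surfaces of Freedman-Quinn \cite{FQ}. The obstruction in Theorem~\ref{thm:closed} is due to Baraglia \cite{Bar21}, and our contribution there is the construction of the bundles.

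\section{Background and Preliminaries}

\subsection{Conventions}
Use cylindrical coordinates on $S^3 = \R^3 \cup \{\infty\}$, and let $\tau(r,\theta,z) = (r,-\theta,-z)$. The \emph{axis} is the fixed circle of $\tau$. A strongly invertible knot is an invariant knot which meets the axis in two points, so that $\tau$ reverses its orientation. Surfaces in $4$-manifolds are products near the boundary, and corners are rounded equivariantly. Families are continuous in the $C^\infty$ topology. Since the antipodal map is free, they can be made smooth in the parameter without losing equivariance.

\begin{defn}
An \emph{$n$-coherent filling} of $K$ is a smooth bundle of pairs $(V_x,\Sigma_x)$ over $S^n$ with fiberwise boundary $S^n \times (S^3,K)$, together with an involution which covers the antipodal map and equals $(-1,\tau)$ on the boundary. Here $V_x$ is a compact connected oriented $4$-manifold with $H_1(V_x)=0$, and $\Sigma_x$ is a connected oriented surface. We require that either $H_2(V_x) = 0$, or $V_x$ has intersection form $\langle -1\rangle$ and $\Sigma_x$ generates $H_2(V_x,\partial V_x)$. We again denote the involution by $\tau$.
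\end{defn}

An $n$-coherent family is the special case in which $V_x = B^4$ with the linear involution.

\subsection{Braided surfaces and Whitehead doubles}\label{sec:braided}
Let $D_j = \{r \le 1,\ z=j\}$. A \emph{positive band} $(i,j;\theta)$ is a band with a positive half-twist which joins $\partial D_i$ to $\partial D_j$ at angle $\theta$, and runs just outside the cylinder $r=1$. A \emph{positive braided surface} $F$ is a union of $d$ such disks and $b$ disjoint positive bands. Its boundary is a closed braid on $d$ strands with exponent sum $b$, and $\chi(F) = d-b$. Note that $\tau$ takes $(i,j;\theta)$ to $(-i,-j;-\theta)$. We call $F$ \emph{symmetric} if it is connected and invariant, contains $D_0$, and has no band at angle $0$ or $\pi$. Then $d$ is odd, and $F$ meets the axis in a diameter of $D_0$.

A \emph{Whitehead double} of $M$ is the boundary of the once-punctured torus obtained by plumbing a small Hopf band to the untwisted annulus around $M$. The core $u$ of the Hopf band has framing $-1$ for the positive double and $+1$ for the negative double. For one of the two orientations of the torus, the push-offs $M^+$ and $u^-$ form a split link, and $u^-$ bounds a small disk disjoint from $M^+$.

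We use the following facts about the standard contact structure.
\begin{enumerate}
\item[(L1)] The right-handed trefoil has a Legendrian representative with $tb=1$. Stabilization lowers $tb$ by one. If $tb(M)=0$, then any neighborhood of $M$ contains untwisted parallel Legendrian copies of $M$ with $tb=0$. It also contains a Legendrian positive Whitehead double of $M$ with $tb=1$; see \cite{Rud95}.
\item[(L2)] The ribbon of a Legendrian graph is isotopic to a positive braided surface \cite[Theorem 2.2]{BaI}. The ribbon has the graph as a spine, and induces the contact framing on its Legendrian cycles.
\end{enumerate}

\section{Families of Disks}\label{sec:disks}

\subsection{Cappings}
For a framed link $\Lambda \subset S^3$, attach $2$-handles to $S^3 \times [0,1]$ along $\Lambda \times \{1\}$, and delete the boundary other than $S^3 \times \{0\}$. Call the result $\cO(\Lambda)$. A \emph{capping} of a framed link $\Lambda'$ in a $4$-manifold $X$ with $S^3 \subset \partial X$ is a collection of disjoint framed disks bounded by $\Lambda'$, which we regard as embedded copies of $D^2 \times D^2$. A capping in $\cO(\Lambda)$ \emph{uses} a component of $\Lambda$ if it meets the corresponding handle. It \emph{lies over} a set $U \subset S^3$ if it is contained in the union of $U \times [0,1]$ and the handles attached within $U$.

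A capping of $\Lambda'$ in $X$ determines an embedding $\cO(\Lambda') \to X$. This sends $S^3 \times [0,1)$ to a thin collar, and the handles to the remainder of the framed disks. Thus cappings can be composed, continuously in compact families. An isotopy from $\Lambda'$ to $\Lambda$ in $U$ gives a capping of $\Lambda'$ in $\cO(\Lambda)$ over $U$, in which each disk uses only the corresponding component.

\begin{lem}\label{lem:pattern}
Let $J$ be a framed knot and $\Lambda \subset \nu(J)$ a framed link. Suppose that $\Lambda$ becomes a $0$-framed unlink when $\nu(J)$ is embedded as a neighborhood of the $0$-framed unknot. Then $\Lambda$ has a capping in $\cO(J)$ over $\nu(J)$.
\end{lem}
\begin{proof}
The union of $\nu(J) \times [0,1]$ and the handle is a $4$-ball, and $\nu(J) \times \{0\}$ is a standard solid torus in its boundary.
\end{proof}

\begin{lem}\label{lem:contraction}
Let $T \subset S^3$ be a connected oriented surface with connected boundary, and let $\alpha = \bigcup \alpha_j$ and $u = \bigcup u_j$ form a geometric symplectic basis. Frame $\partial T$, $\alpha^+$ and $u^-$ by $T$. There is a path of cappings $\delta_s$ of $\partial T$ in $\cO(\alpha^+ \cup u^-)$, for $s \in [-1,1]$, such that $\delta_1$ uses only $\alpha^+$ and $\delta_{-1}$ uses only $u^-$. They are null-homologous and lie over a small neighborhood of $T$. If $\tau$ preserves $T$, reverses its orientation, and exchanges $\alpha_j$ with $u_j$, then we can arrange that $\tau(\delta_s) = \delta_{-s}$ as unframed disks.
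\end{lem}
\begin{proof}
Attach $3$-dimensional $2$-handles to $T \times [-1,1]$ along $\alpha \times \{1\}$ and $u \times \{-1\}$. The result $G$ is a $3$-ball. It embeds in a hypersurface parallel to the deleted boundary of $\cO(\alpha^+ \cup u^-)$, with each handle of $G$ parallel to the core of the corresponding $4$-dimensional handle. A disk in $G$ bounded by $\partial T \times \{0\}$, extended by a product annulus, is a capping of $\partial T$ which is homologous to $T$. Compressing $T \times \{0\}$ along $\alpha$ or along $u$ gives $\delta_1$ or $\delta_{-1}$. Any two disks in $G$ with the same boundary are isotopic, which gives the path.

In the symmetric case, $\tau$ acts on $G$, and this action is conjugate to a rotation \cite{Wal}. The invariant curve $\partial T \times \{0\}$ passes through the two fixed points in $\partial G$, so it bounds an invariant disk $\delta_0$. Choose a path from $\delta_0$ to $\delta_1$ and set $\delta_{-s} = \tau(\delta_s)$.
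\end{proof}

\subsection{Towers}
We now iterate Lemma~\ref{lem:contraction}.

\begin{defn}
A \emph{tower} of height $h$ consists of open sets $U_0 \subset \cdots \subset U_h \subset S^3$ and framed links $J_i \subset U_i$ for $0 \le i \le h$ and $\beta_i \subset U_i - U_{i-1}$ for $1 \le i \le h$. For each $i \ge 1$ we require the following.
\begin{enumerate}
\item $J_i$ is the framed boundary of a disjoint union $T_i \subset U_i$ of once-punctured tori, with symplectic basis $\alpha_i \cup u_i$.
\item $\alpha_i^+ \cup u_i^-$ has a capping in $\cO(J_{i-1} \cup \beta_i)$ over $U_i$, in which the disks for $\alpha_i^+$ use only $J_{i-1}$ and the disks for $u_i^-$ use only $\beta_i$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:tower}
Given a tower, there is a family of null-homologous cappings $\cC(s)$ of $J_h$ in $\cO(J_0 \cup \beta_1 \cup \cdots \cup \beta_h)$ over $U_h$, indexed by $s \in [0,1]^h$, such that:
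\begin{enumerate}
\item if $s_i=0$, then $\cC(s)$ does not use $\beta_i$; and,
\item if $s_i = 1$ for some $i$, then $\cC(s)$ does not use $J_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:contraction} to the components of $T_i$. We obtain a path of cappings of $J_i$ in $\cO(J_{i-1} \cup \beta_i)$ over $U_i$, indexed by $s_i \in [0,1]$. It does not use $\beta_i$ when $s_i=0$, and does not use $J_{i-1}$ when $s_i = 1$. The links $\beta_j$ with $j>i$ lie outside $U_i$, so we may add the cores of their handles. This gives cappings of $J_i \cup \beta_{i+1} \cup \cdots \cup \beta_h$ in $\cO(J_{i-1} \cup \beta_i \cup \cdots \cup \beta_h)$. Compose these for $i = h, \ldots, 1$. The composite can reach the handles of $\beta_i$ only through the $i$th capping of $J_i$. For each $i$, it can reach the handles of $J_0$ only through those of $J_{i-1}$. Both claims follow.
\end{proof}

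\section{A Slice-Bennequin Inequality for Coherent Fillings}\label{sec:bennequin}

By an \emph{$n$-stabilized cylinder} we mean
\[
Z = (S^3 \times [0,1]) \,\#\, n(S^2 \times S^2) \,\#\, 2l\, \CPb \qquad (l \ge 0),
\]
equipped with an involution $\tau$ which is standard near the boundary. We require $\tau$ to exchange the two generators $A_i$, $B_i$ of each $S^2 \times S^2$, and to exchange the exceptional classes in pairs $E_j'$, $E_j''$. The cylinder is oriented so that it can be glued to the outside of $B^4$ along $S^3 \times \{0\}$.

\begin{thm}\label{thm:bennequin}
Let $F$ be a symmetric positive braided surface, and let $S \subset \operatorname{int} F$ be a connected invariant subsurface of genus $a$ with connected boundary. Suppose that $K \times \{0\}$ and $\partial S \times \{1\}$ cobound an invariant, null-homologous annulus in an $n$-stabilized cylinder. Then every $n$-coherent filling of $K$ has genus at least $a$.
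\end{thm}

For the rest of the section, suppose that $(V_x,\Sigma_x)$ is an $n$-coherent filling of genus $g<a$.

\subsection{Closing up}
Let $F$ have $d$ disks and $b$ bands. The braid $\partial F$ is determined by its half over $0 \le \theta \le \pi$. This is a path of configurations whose ends lie in the connected space of symmetric configurations with one point on the axis. After an equivariant isotopy, it is a braid $\gamma \in B_d$ of exponent sum $b/2$. Let $\Delta$ be the positive half-twist. For large even $q$, the braid $\gamma^{-1}\Delta^q$ is a positive word. Set $D = qd$. Adding the letters of this word and their images under $\tau$, we obtain an invariant cobordism of Euler characteristic $b - D(d-1)$ from $\partial F$ to the closure of $\Delta^{2q}$.

Consider the real curve $v^D = w^d + w^D$ in $\CP^2$. It is irreducible, and it is smooth away from the origin. In suitable real coordinates near the origin it is the union of the branches $w = \zeta v^q$ with $\zeta^d=1$. Its link is thus the closure of $\Delta^{2q}$, and complex conjugation acts on it as $\tau$. The Milnor fiber has Euler characteristic $d - D(d-1)$. Hence the part of the curve outside a small ball has Euler characteristic $3D - D^2 - d + D(d-1)$.

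Now glue together $\Sigma_x$, the given annulus, the cobordism $F - S$ pushed into $S^3 \times [0,1]$, the cobordism above, and the outer part of the curve. Let $e_x \in H_2(V_x)$ be the class determined by $\Sigma_x$, which is either zero or a generator. Blow up $D^2 + e_x^2$ real points of the curve near the origin. We obtain a bundle of closed $4$-manifolds $X_x$ and closed connected surfaces $\widehat\Sigma_x \subset X_x$ over $S^n$, with an involution $\tau$ covering the antipodal map and reversing the orientation of the surfaces.

Write $H$ for the hyperplane class and $E_i$ for the new exceptional classes. We identify homology with cohomology and suppress $x$. The class of $\widehat\Sigma_x$ is
\[
\xi = DH - \sum E_i + e, \qquad \text{and we set} \qquad c = 3H - \sum E_i + e + \sum (E_j' - E_j'').
\]
The class $c$ is characteristic. The involution negates $H$, $E_i$, $e$, $\xi$ and $c$. We have $H_1(X_x)=0$ and
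\[
b^+ = n+1, \qquad c^2 - \sigma = 8, \qquad \xi^2 = 0, \qquad c \cdot \xi = 3D - D^2.
\]
Adding up Euler characteristics gives $\chi := \chi(\widehat\Sigma_x) = 3D - D^2 + 2(a-g)$. For large $q$ we therefore have
\begin{equation}\label{eq:violation}
c\cdot \xi < \chi < 0.
\end{equation}

\subsection{The equations}
Choose metrics on the $X_x$ which are preserved by $\tau$; we call such a family \emph{equivariant}. Consider the Seiberg-Witten equations for the spin$^c$ structure determined by $c$:
\[
D_A \psi = 0, \qquad \tfrac{i}{2\pi} F_A^+ = \mathfrak{q}(\psi) + \mu.
\]
Here $A$ is a connection on the determinant line, $\mathfrak q$ is the usual quadratic map, and $\mu$ is a self-dual form. See \cite{KM, Morgan} for the standard theory. Let $\kappa$ be the scalar curvature and $\kappa_- = \max(-\kappa,0)$. When $\mu=0$, the Weitzenb\"ock formula gives $|\psi|^2 \le \max \kappa_-$ and $\|F_A^+\|^2 \le \frac18 \int \kappa_-^2$. Consequently
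\begin{equation}\label{eq:apriori}
\left\| \tfrac{1}{2\pi}F_A \right\|^2 \le \frac{1}{16\pi^2}\int \kappa_-^2 \; - \; c^2.
\end{equation}

For a class $y$, write $y^\pm$ for the self-dual and anti-self-dual parts of its harmonic representative. The classes $H$ and $A_i + B_i$ span a maximal positive subspace. Thus
\[
\omega \mapsto \big(\omega \cdot H,\ \omega\cdot(A_1+B_1),\ \ldots,\ \omega\cdot(A_n+B_n)\big)
\]
identifies the self-dual harmonic forms of any metric with $\R \oplus \R^n$. Under this identification $-\tau_*$ becomes $(1,-1)$. We call a map $S^n \to \R \oplus \R^n$ \emph{equivariant} if it intertwines the antipodal map with $(1,-1)$. For an equivariant family of metrics, both $c^+$ and $\xi^+$ are equivariant maps. Note that $\xi^+$ never vanishes, since $\xi \neq 0$ and $\xi^2=0$.

\begin{lem}\label{lem:start}
There is an equivariant family of metrics for which the equations with $\mu=0$ have no solutions, and for which the first coordinates of $c^+$ and $\xi^+$ are positive.
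\end{lem}
\begin{proof}
Write $X_x$ as a connected sum of $\CP^2$ and another manifold, using an invariant sphere about the origin which encloses all of the blow-ups. Give the punctured $\CP^2$ a conjugation-invariant metric of positive scalar curvature which is a round cylinder near the boundary. This is obtained by applying the radial construction of \cite{GL} to the Fubini-Study metric. Give the other side any equivariant family of metrics with the same boundary behavior, and insert a neck of length $R$. Below, $C$ denotes constants independent of $x$, $R$ and $\varepsilon$.

On the punctured $\CP^2$ with an infinite cylindrical end, $H$ is represented by an exponentially decaying self-dual harmonic form. Cut off a primitive of this form along the end. For any $\varepsilon \in (0,1)$, we obtain a closed compactly supported representative $\omega$ of $H$ with $\|\omega^-\| < \varepsilon$, and hence $\|\omega\|^2 \le 3$. For large $R$ we regard $\omega$ as a form on $X_x$.

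The classes $y = c$ and $y = \xi$ have representatives supported away from the neck, so their harmonic representatives have norm at most $C$. Thus $|y^- \cdot H| \le C \varepsilon$. Since $y \cdot H > 0$, we have $y^+ \cdot H>0$ for small $\varepsilon$.

Suppose that $(A,\psi)$ is a solution. By \eqref{eq:apriori}, $\|F_A\| \le C$. Let $\rho$ equal $1$ on the punctured $\CP^2$ and the first half of the neck, and decrease linearly to $0$ on the second half. Pair the Weitzenb\"ock formula with $\rho^2\psi$. Since $\kappa>0$ on the support of $\rho$, we obtain
\[
\int \rho^2 |\psi|^4 \le C \int |d\rho|^2|\psi|^2 \le C/R.
\]
Hence, for large $R$, the norm of $F_A^+$ on the support of $\omega$ is at most $CR^{-1/2}$. This gives
\[
3 = c \cdot H = \int \tfrac{i}{2\pi}F_A \wedge \omega \le CR^{-1/2} + C\varepsilon,
\]
which is false if we first choose $\varepsilon$ small and then $R$ large.
\end{proof}

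\begin{lem}\label{lem:end}
There is an equivariant family of metrics for which the equations with $\mu=0$ have no solutions, and for which $c^+ - t\xi^+ \neq 0$ for all $t \ge 0$.
\end{lem}
\begin{proof}
Start with any equivariant family. Let $h_x$ be the constant curvature metric of area one in the induced conformal class on $\widehat\Sigma_x$. The boundary $Y_x$ of a thin tubular neighborhood is a circle bundle of degree zero. Subtracting a coexact form from its induced connection gives a flat connection $\vartheta_x$, which we scale so that the fibers have length one. These choices are natural, so the metrics $\vartheta_x^2 + h_x$ are preserved by $\tau$. Make the ambient metrics products with cross-section $(Y_x, \vartheta_x^2 + h_x)$ near $Y_x$, and insert a neck of length $R$. The neck has volume $R$ and scalar curvature $4\pi\chi$.

If a closed $2$-form $\eta$ represents $y$, then $\int \eta \wedge \vartheta_x = \pm\, y \cdot \xi$ on every cross-section. Therefore
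\begin{equation}\label{eq:neck}
\|\eta\|^2 \ge R\,(y\cdot\xi)^2.
\end{equation}
If there is a solution, then \eqref{eq:apriori} and \eqref{eq:neck} give $R\,(c\cdot\xi)^2 \le R\chi^2 + C$, with $C$ independent of $x$ and $R$. For large $R$ this contradicts \eqref{eq:violation}.

Suppose next that $y = c - t\xi$ satisfies $y^+=0$ for some $t \ge 0$. Its harmonic representative then has squared norm
\[
-y^2 = -c^2 + 2t\, c\cdot\xi \le -c^2.
\]
Since $y \cdot \xi = c\cdot\xi \neq 0$, this contradicts \eqref{eq:neck} once $R$ is large, uniformly in $t$.
\end{proof}

\subsection{Wall crossing}

\begin{proof}[Proof of Theorem~\ref{thm:bennequin}]
Join the metrics of Lemmas~\ref{lem:start} and \ref{lem:end} by an equivariant family indexed by $(x,t) \in S^n \times [0,1]$. Choose perturbations which satisfy $\mu_{-x,t} = -\tau_*\mu_{x,t}$ and vanish near $t=0$ and $t=1$. Let $\mathcal M$ be the parametrized moduli space. It is compact, and it is empty over $t=0$ and $t=1$.

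Charge conjugation identifies the solutions for $(c,\mu)$ with the solutions for $(-c,-\mu)$. Composing it with $\tau$ gives an involution of $\mathcal M$ covering $(x,t) \mapsto (-x,t)$. This does not depend on a lift of $\tau$ to spinors, as any two lifts differ by a gauge transformation. Let $\overline{\mathcal M}$ be the quotient. Over small open sets of $\RP^n \times [0,1]$, it is an ordinary parametrized moduli space, and the perturbation can be varied freely there. The usual transversality results \cite{KM, LL} are local in the base, so they apply to $\overline{\mathcal M}$.

Let $\varphi \colon S^n \times [0,1] \to \R \oplus \R^n$ be the harmonic part of $c^+ - \mu$. There is one reducible over each zero of $\varphi$, and there are no others. For generic $\mu$, the irreducible part of $\overline{\mathcal M}$ is a manifold of dimension
\[
\tfrac14(c^2 - \sigma) - (1+b^+) + (n+1) = 1.
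\]
Moreover, $\varphi$ is transverse to zero and the Dirac operator is surjective at the reducibles. Its complex index is $(c^2-\sigma)/8 = 1$, so each reducible has a neighborhood homeomorphic to $\mathbb{C}/S^1 = [0,\infty)$. Thus $\overline{\mathcal M}$ is a compact $1$-manifold whose boundary is the set of reducibles. It follows that the number of antipodal pairs of zeros of $\varphi$ is even.

This parity is a relative Euler number on $\RP^n \times [0,1]$. It depends only on the homotopy classes of $\varphi|_{t=0}$ and $\varphi|_{t=1}$ among nowhere vanishing equivariant maps. By Lemma~\ref{lem:start}, $\varphi|_{t=0}$ is homotopic to the constant $(1,0)$. By Lemma~\ref{lem:end}, $\varphi|_{t=1}$ is homotopic to $-\xi^+$. Since $\xi^+$ vanishes for no metric, we may deform the metrics back to $t=0$, where the first coordinate of $-\xi^+$ is negative. Thus $\varphi|_{t=1}$ is homotopic to the constant $(-1,0)$. We may therefore compute the parity using
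\[
(x_0,\ldots,x_n,t) \mapsto \big(1-2t,\ t(1-t)(x_1,\ldots,x_n)\big).
\]
This map has exactly one antipodal pair of zeros, and they are transverse. This is a contradiction.
\end{proof}

\section{The Knots}\label{sec:knots}

Fix a sequence as in Theorem~\ref{thm:main}, and choose $k$ such that $a_k = m := \max_n a_n$. If $m=0$ we take the unknot, so assume $m \ge 1$. Set $m_0 = a_0$ and $m_i = a_i - a_{i-1}$.

\subsection{An iterated Whitehead link}
In this subsection all doubles are positive and all knots are $0$-framed. Let $J_0$ be the Whitehead double of the right-handed trefoil. Suppose that $J_i$ has been defined, with $i \le k$. In a thin neighborhood $\nu(J_i)$, choose $m_i+1$ disjoint solid tori whose cores are untwisted parallel copies of $J_i$. In each one, place the Whitehead double of its core. The first $m_i$ of these knots form a link $\cL_i$. If $i=k$, discard the last one and stop. Otherwise, call the last solid torus $Y_{i+1}$, and call the knot inside it $M_{i+1}$. Let $T_{i+1} \subset Y_{i+1}$ be the plumbed torus bounded by the Whitehead double of $M_{i+1}$, and set $J_{i+1} = \partial T_{i+1}$. We take $\nu(J_{i+1}) \subset Y_{i+1}$.

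For $1 \le i \le k$, let $u_i$ be the core of the Hopf band of $T_i$. Let $Q_i \cong D^2 \times [0,1]$ be a small ball in $Y_i - M_i$ around a cocore of this band, such that $T_i \cup \nu(J_i)$ meets $\partial Q_i$ only in the two end disks. We choose the Hopf band of $T_i$ and the ball $Q_i$ away from $Q_1, \ldots, Q_{i-1}$.

Number the components of $\cL = \cL_0 \cup \cdots \cup \cL_k$ as $\ell_1, \ldots, \ell_m$, so that the first $a_i$ of them form $\cL_0 \cup \cdots \cup \cL_i$. Write $\cL_{\ge i} = \cL_i \cup \cdots \cup \cL_k$. Join each $\ell_j$ to a point $o \notin \nu(J_0)$ by an arc, which we call its \emph{tail}. We choose the tails to be disjoint except at $o$, and to miss all of the $Q_i$. We also require the tails of $\cL_i$ to miss $Y_{i+1}$.

By (L1), $\cL$ is isotopic to a Legendrian link all of whose components have $tb=1$. After a small isotopy the tails are Legendrian too. By (L2), the resulting graph is a spine of a surface $F_0$ which induces the framing $+1$ on each $\ell_j$, and which is isotopic to a positive braided surface.

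\subsection{A symmetric surface}
Put $F_0$ in braided form on the disks $D_{m+2}, \ldots, D_p$. Join $D_{m+1}$ by one positive band to the boundary component of $F_0$ which passes by $o$. This does not change the isotopy class of $F_0$. The ball $\{z \le m + 3/2\} \cup \{\infty\}$ meets the new surface in a standard half-disk, so an ambient isotopy preserving the surface carries it to a small ball at the boundary near $o$. We may therefore assume that $o \in D_{m+1}$, and that $\nu(J_0)$ and all of its contents lie in $\{z > m+3/2\}$. We may also assume that no band is at angle $0$ or $\pi$.

Choose angles $0 < \theta_m < \theta_m' < \cdots < \theta_1 < \theta_1' < \pi/2$, and distinct angles $\phi_1, \ldots, \phi_m$ slightly less than $\pi$. Add the disks $D_0, \ldots, D_m$ and the positive bands
\[
(0,j;\theta_j), \qquad (0,j;-\theta_j'), \qquad (j,m+1;\phi_j) \qquad (1 \le j \le m).
\]
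The union of this surface with its image under $\tau$ is a symmetric positive braided surface $F$.

Let $c_j \subset D_0$ be the chord from angle $-\theta_j'$ to angle $\theta_j$. It crosses $\tau(c_j)$ once, on the axis, and it is disjoint from $c_i \cup \tau(c_i)$ for $i \neq j$. The chord $c_j$, its copy in $D_j$, and the first two bands above form a curve $h_j \subset F$. This is the core of a positive Hopf band, so it has framing $-1$. Join $h_j$ to $\ell_j$ by an arc in $F$ which crosses $D_j$, runs over the band $(j,m+1;\phi_j)$, and follows the tail of $\ell_j$. For a suitable ordering of the $\phi_j$, these arcs are disjoint. Let $L_j \subset F$ be the band sum of $h_j$ and $\ell_j$ along this arc. Its framing is $-1+1=0$.

For an interval $I \subset \{1,\ldots,m\}$, let $S_I \subset F$ be a thin invariant neighborhood of the curves $L_j$ and $\tau(L_j)$ for $j \in I$, together with the segment of the axis joining their crossing points. Set $S = S_{\{1,\ldots,m\}}$. We record three properties.

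\begin{enumerate}
\item[(S1)] $S_I$ has genus $|I|$, its boundary is a strongly invertible knot, and the curves $L_j$, $\tau(L_j)$ form a geometric symplectic basis.
\item[(S2)] The upward push-off $L_j^+$ is isotopic to $\ell_j$ as a framed knot. These isotopies have disjoint supports in $\{z>0\}$, and the $j$th misses $S_I$ if $j \notin I$.
\item[(S3)] If $I = \{1,\ldots,a_i\}$ with $i<k$, then $S_I$ misses $Y_{i+1}$.
\end{enumerate}

For (S2), note that $h_j$ bounds the vertical rectangle $c_j \times [0,j]$, slightly enlarged to reach the bands. The chords $c_j$ approach angle $0$ as $j$ increases, while the connecting arcs head towards angle $\pi$. Thus the rectangles are disjoint from each other and from the interiors of the connecting arcs. Shrink $h_j^+$ across its rectangle and retract it along the arc. The other two properties are immediate from the construction.

\subsection{Rerouting the clasps}
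Let $\iota$ be the involution of $\CP^1 \times \CP^1$ which exchanges the factors, and let $C$ be the graph of $w \mapsto w/(1+w)$. Then $\iota(C)$ is the graph of $w \mapsto w/(1-w)$, and these spheres meet only at the origin. Blow up one other point of $C$ and its image under $\iota$, so that both spheres have square $+1$. Now remove a small invariant ball about the origin. What remains of the spheres is a pair of disjoint disks. Their boundaries are unknots $\beta$ and $\iota(\beta)$, on which the disks induce the framing $+1$.

Choose disjoint small invariant closed balls $\Omega_1, \ldots, \Omega_k$ centered on the axis, far from $F$ and $\nu(J_0)$. In each one, place an equivariant copy $\beta_i \cup \tau(\beta_i)$ of this link, preserving the ambient orientation. Then:
\begin{enumerate}
\item[(B1)] With framing $0$, the unknot $\beta_i$ bounds a framed disk in $\Omega_i \times [0,1]$.
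\item[(B2)] With framing $+1$, the knots $\beta_i \times \{0\}$ and $\tau(\beta_i)\times\{0\}$ bound disjoint framed disks in $(\Omega_i \times [0,1]) \,\#\, (S^2 \times S^2) \,\#\, 2\CPb$. These are exchanged by an involution of the kind that occurs in a stabilized cylinder.
\end{enumerate}

Choose disjoint arcs $\gamma_i \subset \{z>0\} \cup \Omega_i$ from the side of $Q_i$ to $\beta_i$. We require $\gamma_i \cup \beta_i$ to be disjoint from its image under $\tau$. We also require the interior of $\gamma_i$ to miss $S$, $T_i$, $\nu(J_i)$, the small disk bounded by $u_i^-$, the supports in (S2), all of the $Q_j$, and the $\Omega_j$ with $j \ne i$. Let $N_i$ be a thin open neighborhood of $\gamma_i \cup \beta_i$.

Re-embed $Q_i$ in $Q_i \cup N_i$, fixing its end disks, by band summing its core with $\beta_i$ along $\gamma_i$. We give $\beta_i$ the framing $+1$ in this band sum. We call this the \emph{$i$th rerouting}. It carries along whatever passes through $Q_i$ from end to end, together with any framings.

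Let $S_I'$, $S'$, $L_j'$ and $\cL_i'$ be the results of all $k$ reroutings. Let $T_i'$, $u_i'$, $J_i'$ and $\nu(J_i)'$ be the results of the first $i$ reroutings, and let $Y_i'$ and $M_i'$ be the results of the first $i-1$. Properties (S1)--(S3) continue to hold for the rerouted objects. Define
\[
K = \partial S'.
\]
We also set
\[
U_i = \Big(\{z>0\} - \bigcup_j \Omega_j\Big) \cup N_1 \cup \cdots \cup N_i, \qquad W_i = Y_i' \cup N_i \cup \cdots \cup N_k.
\]
The set $U = U_k$ is disjoint from $\tau(U)$. We have $W_{i+1} \subset W_i \subset U$. By (S3), $W_{i+1}$ misses $S'_{\{1,\ldots,a_i\}}$, and it also misses $\cL_i'$.

\begin{lem}\label{lem:istower}
Give each $\beta_i$ the framing $0$. Then the sets $U_i$ and the links $J_i'$ and $\beta_i$ form a tower of height $k$.
\end{lem}
\begin{proof}
We have $J_i' = \partial T_i'$, with basis $M_i' \cup u_i'$. The curve $u_i'$ has framing $-1+1=0$. Shrinking $u_i^-$ across its small disk and retracting along $\gamma_i$ gives an isotopy in $U_i$ from $(M_i')^+ \cup (u_i')^-$ to $M_i' \cup \beta_i$. By Lemma~\ref{lem:pattern}, $M_i'$ has a capping in $\cO(J_{i-1}')$ over $\nu(J_{i-1})' \subset U_{i-1}$. This capping misses $\beta_i \times [0,1]$.
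\end{proof}

\begin{lem}\label{lem:downward}
For $0 \le i \le k$, the link $\cL'_{\ge i}$ has a capping in $\cO(J_i')$ over $U$. For $1 \le i \le k$, it also has a capping in $\cO(M_i')$ over $W_i$.
\end{lem}
\begin{proof}
We argue by downward induction, omitting $M_{k+1}'$ and $W_{k+1}$ when $i=k$. The capping of $\cL'_{\ge i+1}$ over $W_{i+1}$ misses $\cL_i' \times [0,1]$. Hence $\cL'_{\ge i}$ has a capping in $\cO(\cL_i' \cup M_{i+1}')$. The link $\cL_i' \cup M_{i+1}'$ satisfies the hypothesis of Lemma~\ref{lem:pattern} in $\nu(J_i)'$. This gives a capping of $\cL'_{\ge i}$ in $\cO(J_i')$ over $\nu(J_i)' \cup W_{i+1}$. If $i \geq 1$, compressing $T_i'$ along $M_i'$ gives a capping of $J_i'$ in $\cO(M_i')$, and the composite lies over $W_i$.
\end{proof}

\subsection{Upper bounds}
Pushing $S'$ into $B^4$ shows that $\eg(K) \le m$.

\begin{lem}\label{lem:upper}
For all $n$, we have $\cg{n}(K) \le a_n$.
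\end{lem}
\begin{proof}
We may assume that $a_n<m$, so that $n<k$. Let $I = \{a_n+1,\ldots,m\}$, and take $S_I'$ to lie in the interior of $S'$. Then $S' - S_I'$ gives an invariant cobordism of genus $a_n$ from $K$ to $\partial S_I'$. It thus suffices to find an $n$-coherent family of disks for $\partial S_I'$.

Let $\Lambda$ be the union of the $(L_j')^+$ for $j \in I$, and let $\Theta = J_0 \cup \beta_1 \cup \cdots \cup \beta_{n+1}$. By (S2) and Lemma~\ref{lem:downward}, $\Lambda$ has a capping in $\cO(J_{n+1}')$ over $U$. Compose it with the family of Lemma~\ref{lem:tower} for the first $n+1$ stages of our tower. We obtain cappings $\cC(s)$ of $\Lambda$ in $\cO(\Theta)$ over $U$, with the two properties in that lemma.

Regard $S^n$ as $\{x \in \R^{n+1} : \max|x_i| = 1\}$, and put
\[
s_i(x) = \min\big(1,\ 2\max(x_i,0)\big), \qquad p(x) = \max\big(0,x_1,\ldots,x_{n+1}\big).
\]
Let $r(x)$ be the point of $[-1,1]$ nearest to $2(p(x) - p(-x))$. Since $U \cap \tau(U) = \emptyset$, the union of $\cC(s(x))$ and $\tau\,\cC(s(-x))$ is a capping of $\Lambda \cup \tau\Lambda$. It determines embeddings
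\[
f_x \colon \cO(\Lambda \cup \tau\Lambda) \to \cO(\Theta \cup \tau\Theta) \qquad \text{with} \qquad f_{-x} = \tau f_x \tau.
\]
Apply the symmetric case of Lemma~\ref{lem:contraction} to $S_I'$, and set $\Delta_x = f_x(\delta_{r(x)})$. Since $r(-x) = -r(x)$, we have $\Delta_{-x} = \tau(\Delta_x)$.

We claim that $\Delta_x$ does not use $J_0$. If $p(x) \ge 1/2$, then some $s_i(x)$ equals $1$, so $\cC(s(x))$ does not use $J_0$. If $p(x)<1/2$, then $p(-x)=1$ and $r(x)=-1$, so $\delta_{r(x)}$ does not use $\Lambda$ at all. By symmetry, $\Delta_x$ does not use $\tau(J_0)$ either. Furthermore, $\Delta_x$ uses $\beta_i$ only if $x_i>0$, and uses $\tau(\beta_i)$ only if $x_i<0$.

The disks of (B1) and their images under $\tau$ define an equivariant map $\Phi$ to $B^4$ from the collar together with the handles of the $\beta_i$ and $\tau(\beta_i)$. The balls $\Omega_i$ are disjoint, so $\Phi$ is an embedding on the union of the collar with any set of handles that contains no pair $\beta_i$, $\tau(\beta_i)$. Hence the disks $\Phi(\Delta_x)$ are embedded, and they form an $n$-coherent family.
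\end{proof}

\begin{lem}\label{lem:top}
The knot $K$ bounds a $\tau$-invariant locally flat disk in $B^4$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:contraction} to $S'$. Compose $\delta_0$ with the isotopies of (S2), the capping of $\cL'$ in $\cO(J_0)$ from Lemma~\ref{lem:downward}, and their images under $\tau$. This gives an invariant smooth disk for $K$ in $\cO(J_0 \cup \tau J_0)$. The knot $J_0$ has Alexander polynomial one. It therefore bounds a flat disk with a normal bundle in the half of $B^4$ that is cut off by the equatorial $3$-ball and contains $\{z>0\}$ \cite[Theorem 11.7B]{FQ}. This disk is disjoint from its image under $\tau$. We thus obtain an equivariant topological embedding of $\cO(J_0 \cup \tau J_0)$ in $B^4$.
\end{proof}

\subsection{Lower bounds}

\begin{lem}\label{lem:lower}
Every $n$-coherent filling of $K$ has genus at least $a_n$.
\end{lem}
\begin{proof}
Restricting the filling to a smaller sphere if necessary, we may assume that $n \le k$. We may also assume that $a_n>0$. Let $I_0 = \{1,\ldots,a_n\}$ and $I = \{a_n+1,\ldots,m\}$. We construct an invariant null-homologous annulus from $K$ to $\partial S_{I_0}$ in an $n$-stabilized cylinder.

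We first discard the bands indexed by $I$, if there are any. The surface $S' - (S_{I_0}' \cup S_I')$ gives an invariant pair of pants from $K$ to $\partial S_{I_0}' \cup \partial S_I'$. The knot $M_{n+1}'$ is a positive Whitehead double in the solid torus $Y_{n+1}'$. The core of its Hopf band is a small $(-1)$-framed unknot, which bounds a framed disk in $(Y_{n+1}' \times [0,1]) \,\#\, \CPb$. Compressing along this disk gives a null-homologous capping of $M_{n+1}'$.

Apply Lemma~\ref{lem:contraction} to $S_I'$. Compose $\delta_0$ with the isotopies of (S2), the capping of $\cL'_{\ge n+1}$ over $W_{n+1}$, the capping of $M_{n+1}'$ just constructed, and the images of all of these under $\tau$. We obtain an invariant null-homologous disk for $\partial S_I'$ in $(S^3 \times [0,1]) \,\#\, 2\CPb$. Each step lies over a set disjoint from $S_{I_0}'$, so this disk misses $\partial S_{I_0}' \times [0,1]$. Capping off one leg of the pair of pants gives an annulus from $K$ to $\partial S_{I_0}'$.

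By (S3), $S_{I_0}'$ is obtained from $S_{I_0}$ by the first $n$ reroutings alone. We undo these one at a time. The core of the re-embedded $Q_i$ is the framed band sum of its original core with $\beta_i$. Splitting off $\beta_i$ by a saddle and capping it with the disk of (B2) gives a framed concordance, rel ends, between these two arcs. Its tubular neighborhood is a copy of $Q_i \times [0,1]$, which carries a product concordance of the strands passing through $Q_i$. By (B2), this neighborhood is disjoint from its image under $\tau$, so we may perform both concordances at once. The result is null-homologous, because $\partial S_{I_0}$ passes through $Q_i$ algebraically zero times. Each rerouting costs one $S^2 \times S^2$ and two blow-ups.

Since $S_{I_0} \subset F$ has genus $a_n$, the claim now follows from Theorem~\ref{thm:bennequin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
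Lemmas~\ref{lem:upper} and \ref{lem:lower} give $\cg{n}(K) = a_n$. Then $m = \cg{k}(K) \le \eg(K) \le m$. The last assertion is Lemma~\ref{lem:top}.
\end{proof}

\begin{rmk}
If $a_n = 0 < a_{n+1}$, then the family in Lemma~\ref{lem:upper} is an essential map from $S^n$ to the space of smooth slice disks for $K$. Indeed, a null-homotopy and its image under $\tau$ would form an $(n+1)$-coherent family.
\end{rmk}

\section{Applications to $4$-Manifolds}

\subsection{Strong corks}

\begin{proof}[Proof of Theorem~\ref{thm:cork}]
Let $K$ be the knot of Section~\ref{sec:knots} with $a_i=0$ for $i \le n$ and $a_i=1$ for $i>n$. Let $Y = S^3_{+1}(K)$, with the involution induced by $\tau$.

Take an $n$-coherent family of slice disks for $K$. They share an invariant collar. Blow up equivariantly at a fixed point of this collar, and let $\Sigma_x \subset B^4 \,\#\, \CPb$ be the proper transforms. Each is a disk which represents a generator and induces the framing $+1$ on $K$. Its exterior $W_x$ is a homology ball with boundary $Y$. The exceptional sphere meets $\Sigma_x$ once, so the meridian is null-homotopic in $W_x$. Thus $W_x$ is contractible.

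The space of parametrized tubular neighborhoods of a disk which are standard near its boundary is contractible, by Smale's theorem on $\Diff(D^2,\partial)$ and the contractibility of $\Omega^2 SO(2)$. We may therefore choose such neighborhoods equivariantly in $x$. The $W_x$ then descend to a bundle over $\RP^n$ with the required boundary. Let $W$ be its fiber. This proves (1).

Apply the same construction to the invariant disk of Lemma~\ref{lem:top}. That disk is smooth in $\cO(J_0 \cup \tau J_0)$, so it has an invariant tubular neighborhood. We obtain a locally linear involution of a contractible topological $4$-manifold with boundary $Y$. This manifold is homeomorphic to $W$ rel boundary \cite{Freedman, FQ}, which proves (3).

Finally, suppose that $\tau$ extends $(n+1)$-coherently over a homology ball. Pull the bundle back to $S^{n+1}$, and attach to each fiber the equivariant $2$-handle which undoes the surgery. The new fibers have boundary $S^3$ and intersection form $\langle -1 \rangle$. The cocores are disks which are bounded by $K$ and generate the relative homology. They form an $(n+1)$-coherent filling of genus zero, contradicting Lemma~\ref{lem:lower}. This proves (2).
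\end{proof}

\subsection{Closed $4$-manifolds}
We use two known results. The first is Casson's embedding theorem \cite{Casson}; see also \cite[Sections 2--3]{Freedman} and \cite[Section 9.3]{GS}. For every $h$, the $K3$ surface contains a compact submanifold $\mathcal T$ with simply connected complement, which consists of a $0$-handle and six Casson towers of height $h$ attached along three split $0$-framed Hopf links. The standard Kirby diagram of $\mathcal T$ shows that $\partial \mathcal T$ is $0$-surgery on a link $J_h$ of the following form. The link $J_0$ is a split union of three Hopf links, and $J_i$ consists of Whitehead doubles, of either sign, of untwisted parallel copies of the components of $J_{i-1}$. If $J_h$ has $r$ components, then $\chi(\mathcal T) = 7-r$ and $\sigma(\mathcal T)=0$.

The second is Baraglia's theorem \cite[Theorem 1.1]{Bar21}. Suppose that a smooth bundle of closed oriented $4$-manifolds $X$ over a compact base has a fiberwise spin$^c$ structure with first Chern class $c$ on the fiber. If the Euler class of the bundle $H^+$ is nonzero, then $c^2 \le \sigma(X)$.

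\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We may assume that $n \ge 2$. Take $h = n+2$, and place the links $J_i$ in $\{z>0\}$. For each Hopf band used in forming $J_1, \ldots, J_h$, choose a small invariant ball $\Omega$ centered on the axis. In its upper half, place an unknot with the same framing $\pm 1$ as the core of the band. Let $\beta_i$ be the union of the unknots belonging to the $i$th stage. Let $U_i$ be $\{z>0\}$ with the balls of the later stages removed. The cores of the Hopf bands at each stage form a split unlink, so by Lemma~\ref{lem:pattern} these data form a tower.

Let $P = (S^2 \times S^2) \,\#\, 2\CPb$, with the involution which acts by complex conjugation on $S^2 \times S^2$ and exchanges the blow-ups. It contains embedded spheres of square $+1$ and of square $-1$. Form an equivariant connected sum $V$ of $B^4$ with one copy of $P$ below each ball $\Omega$. Let $N$ be the number of summands; we add further copies if needed so that $N \ge 4$. Tubing with these spheres, we see that each component of each $\beta_i$ bounds a framed disk in its own summand. Among these disks and their images under $\tau$, the only intersections are between a disk and its own image.

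Regard $S^n$ as $\{x \in \R^h : \sum x_i = 0,\ \max|x_i|=1\}$, and put $s_i(x) = \min(1, h\max(x_i,0))$. Every such $x$ has a coordinate which is at least $1/h$, so some $s_i(x)$ equals $1$. By Lemma~\ref{lem:tower}, the capping $\cC(s(x)) \cup \tau\,\cC(s(-x))$ uses neither $J_0$ nor $\tau(J_0)$, and never uses both $\beta_i$ and $\tau(\beta_i)$. As in Lemma~\ref{lem:upper}, we obtain an equivariant family of null-homologous cappings of $J_h \cup \tau J_h$ in $V$, indexed by $S^n$.

Let $G_x$ be their exteriors. Then $\partial G_x = \partial\mathcal T \,\#\, \partial\mathcal T$, and $\tau$ exchanges the summands. This involution extends over $X_0 \,\natural\, X_0$, where $X_0 = K3 - \operatorname{int}\mathcal T$. The manifolds
\[
X_x = (X_0 \,\natural\, X_0) \cup G_x
\]
therefore descend to a smooth bundle over $\RP^n$. Let $X$ be its fiber and $f$ its monodromy. Since $n \ge 2$, we have $f^2=1$ in $\pi_0\Diff(X)$.

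The group $\pi_1(G_x)$ is normally generated by meridians, and $X_0$ is simply connected, so $X$ is simply connected. Additivity gives $b_2(X) = 32 + b_2(V)$ and $\sigma(X) = \sigma(V) - 32$. Hence $b^+(X) = b^+(V) = N$. Since the disks are null-homologous, inclusion identifies $H_2(G_x)$ with $H_2(V)$, and $f$ acts on this sublattice of $H_2(X)$ as $\tau$ does. Thus $f$ acts by $-1$ on a maximal positive subspace. In particular, $f$ has order two, and we have shown that it is $n$-realizable.

The map $H_1(\partial G_x) \to H_1(G_x)$ is an isomorphism. So $H_2(X)$ is generated by $H_2(G_x)$ and $H_2(X_0 \,\natural\, X_0)$, which are orthogonal, and the latter is even. Let $c \in H_2(V)$ be the sum of the $2N$ exceptional classes, with signs chosen so that $c$ is invariant. Then $c$ is characteristic for $X$, and $c^2 = \sigma(V) = \sigma(X)+32$.

Suppose that $f$ is the monodromy of a smooth bundle over $\RP^N$. Since $X$ is simply connected and $H^3(\RP^N;\Z)=0$, the class $c$ extends over the total space. Its reduction differs from $w_2$ of the vertical tangent bundle by a class pulled back from $H^2(\RP^N;\Z/2)$, and every such class has an integral lift. Thus there is a fiberwise spin$^c$ structure with first Chern class $c$ on the fiber. The bundle $H^+$ is a sum of $N$ copies of the tautological line bundle, so $w_N(H^+) \neq 0$. Its Euler class is therefore nonzero, and Baraglia's theorem gives $c^2 \le \sigma(X)$. This contradiction shows that $f$ is not $N$-realizable.
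\end{proof}

\end{document}
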